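\documentclass[oneside,a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\def\A{\mathcal{A}}
\def\U{\mathcal{U}}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\KK{\mathbb{K}}
\def\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}

\title[Localization in the nonlinear Anderson model]
{On the persistence of localization in the nonlinear Anderson model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Nonlinear Anderson model; dynamical localization; Gram matrix; small denominators; prethermalization}

\begin{document}

\begin{abstract}
The nonlinear Anderson model is the equation $i\dot u=Hu+\beta|u|^2u$ on $\ZZ^d$, where $H$ is a discrete Schr\"odinger operator with i.i.d. potential. We suppose that the potential has a bounded and compactly supported density, and that $H$ is localized at all energies. This holds at any disorder if $d=1$, and at large disorder if $d\ge2$. Keeping the disorder fixed, we prove that, whatever the value of $A$, a wave packet does not spread before time $|\beta|^{-A}$: all its moments stay bounded, uniformly in $\beta$. We also prove that, in thermal equilibrium and in the limit of infinite volume, most actions of the linear modes are almost constant up to the same time. Earlier bounds to all orders for this equation required either a hopping term tending to zero with $\beta$, or conjectures on small denominators. Our main tool is a lower bound for the Gram matrix of the squared eigenfunctions. It adapts an argument of Castell, Guillotin-Plantard, P\`ene and Schapira on Brownian local times.
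\end{abstract}
\maketitle

\section{Introduction}

\subsection{The model and some known results}
Let $d\ge1$, and let $(V_x,x\in\ZZ^d)$ be independent random variables with a common bounded density $\rho$, supported in $[-M,M]$. We write $x\sim y$ for nearest neighbours, $|x|$ for the sup norm, and $B_r:=\{x\in\ZZ^d:|x|\le r\}$. The {\it Anderson operator} is
$$(Hu)_x:=-\sum_{y\sim x}u_y+V_xu_x,$$
and the {\it nonlinear Anderson model} is the equation
\begin{equation}\label{nls}
i\dot u_x=(Hu)_x+\beta|u_x|^2u_x,
\end{equation}
with $\beta\in\RR$. It is globally well posed in $\ell^2(\ZZ^d)$ and preserves the norm.

For a finite set $\Lambda\subset\ZZ^d$, let $H_\Lambda$ be the restriction of $H$ to $\ell^2(\Lambda)$. Its eigenvalues $E_1<\dots<E_{|\Lambda|}$ are a.s. simple, and we denote by $\varphi_\alpha$ the real normalized eigenfunctions. An index $\alpha$ is called a {\it mode} of $\Lambda$. Its {\it centre} $x_\alpha$ is the first point, in lexicographic order, where $|\varphi_\alpha|$ is maximal. Set
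$$Q_\Lambda(x,y):=\sum_\alpha|\varphi_\alpha(x)\varphi_\alpha(y)|.$$
We say that $H$ is {\it completely localized} if there are $C_0,\mu>0$ such that
\begin{equation}\label{loc}
\EE[Q_\Lambda(x,y)]\le C_0\,e^{-\mu|x-y|}\quad\textrm{for all finite }\Lambda\textrm{ and all }x,y\in\Lambda.
\end{equation}
This is true for every $\rho$ when $d=1$ \cite{KS}, and in any dimension when $\|\rho\|_\infty$ is below a constant depending on $d$ \cite{AM,A}; see also the book \cite{AW2}. It implies that a wave packet never spreads when $\beta=0$.

What remains of this when $\beta\ne0$ is a much debated question, for which we refer to the survey \cite{FKS3}. Simulations show a slow spreading \cite{PS,FKSk}, while perturbative arguments suggest that nothing happens before a time larger than any power of $1/|\beta|$. The rigorous results are of several kinds.
\begin{itemize}
\item Special solutions which stay localized forever were constructed by Bourgain and Wang \cite{BW} at large disorder, following \cite{FSW}, and by Liu and Wang \cite{LW} at any disorder when $d=1$. These results do not concern general initial data.
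\item If the hopping term is multiplied by a small parameter $\kappa_0$, Wang and Zhang \cite{WZ} proved for $d=1$ that general data stay localized for times $(\kappa_0+|\beta|)^{-A}$. See \cite{CSZ} for longer times and \cite{CSW} for $d\ge2$. At fixed disorder, these times remain bounded as $\beta\to0$.
\item At fixed disorder and for $d=1$, Fishman, Krivolapov and Soffer reached times of order $\beta^{-2}$ \cite{FKS1}. They also built an expansion to all orders \cite{FKS2}, whose control rests on conjectures about the denominators $\sum_\alpha c_\alpha E_\alpha$, with $c_\alpha\in\ZZ$.
\item De Roeck, Huveneers and Pro\'sniak \cite{DHP} obtained bounds to all orders at fixed disorder for another model, the one-dimensional Klein--Gordon chain in thermal equilibrium. There the frequencies are square roots of eigenvalues, so that adding a constant to the potential moves the denominators. For \eqref{nls} such a shift is a change of gauge, and it moves none of them.
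\end{itemize}
In this paper we prove localization to all orders in $\beta$ for \eqref{nls}, in every dimension, under the sole assumption \eqref{loc}.

\subsection{Statement of the results}
\subsubsection{Squared eigenfunctions and small denominators}
The gradient of $\sum c_\alpha E_\alpha$ with respect to the potential is $\sum c_\alpha\varphi_\alpha^2$. So we need the functions $\varphi_\alpha^2$ to be quantitatively linearly independent, even when they overlap. Say that a mode is {\it $r$-interior} if $x_\alpha+B_r\subset\Lambda$. Let $\lambda_{k,r}(\Lambda)$ be the minimum, over all distinct $r$-interior modes $\alpha_1,\dots,\alpha_k$, of the smallest eigenvalue of the Gram matrix
$$\left(\langle\varphi_{\alpha_i}^2,\varphi_{\alpha_j}^2\rangle\right)_{1\le i,j\le k},$$
with the convention $\min\emptyset=+\infty$.

\begin{thm}\label{gram}
For every $k\ge1$, there exist $r\ge1$, $a>0$ and $C>0$, such that for all finite $\Lambda\subset\ZZ^d$ and all $\tau\in(0,1)$,
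$$\PP\left(\lambda_{k,r}(\Lambda)\le\tau\right)\le C\,|\Lambda|^4\,\tau^a.$$
\end{thm}

\begin{thm}\label{denom}
For every $q\ge1$, there exist $r\ge1$, $a>0$ and $C>0$, such that for all finite $\Lambda\subset\ZZ^d$ and all $\delta\in(0,1)$, the following holds with probability at least $1-C|\Lambda|^{q+4}\delta^a$. Every nonzero integer vector $(c_\alpha)$, supported on the $r$-interior modes and with $\sum|c_\alpha|\le q$, satisfies
$$\Big|\sum_\alpha c_\alpha E_\alpha\Big|>\delta.$$
\end{thm}

Assumption \eqref{loc} is not needed for these two statements. Motivated by the work of Fishman, Krivolapov and Soffer, Aizenman and Warzel \cite{AW1} bounded the joint law of several eigenvalues under the condition that the squared eigenfunctions have distinct profiles, and asked whether this condition is typical for overlapping eigenfunctions. The case of two eigenfunctions was studied by Klopp \cite{K}, for $d=1$, and for energies far enough apart when $d\ge2$.

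Theorem \ref{gram} is modelled on the main estimate of Castell, Guillotin-Plantard, P\`ene and Schapira \cite{CGPS}, who bound the smallest eigenvalue of a Gram matrix of Brownian local times. They normalize the largest coefficient of a linear combination, and look near a point where the corresponding local time is not small. There the Ray--Knight theorem supplies as many fresh random coordinates as one wishes, too many to stay close to an affine space of fixed dimension. We follow this plan, with squared eigenfunctions as occupation densities. The Ray--Knight theorem is replaced by the eigenvalue equation, read as a recursion which uses one fresh variable at each site.

Two difficulties are new. All the eigenfunctions depend on the same fresh variables, and the number of free parameters grows with the region, since it includes the boundary values. We therefore count dimensions with transcendence degrees, and show that an exact relation would force the supports of the eigenfunctions to grow exponentially. The \L ojasiewicz inequality then makes the result quantitative. The comparison of surface with volume is familiar from the study of the density of states \cite{DS}.

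\subsubsection{The nonlinear dynamics}
Let $\U_R$ be the set of functions supported in $B_R$ with $\ell^2$-norm at most one. Our main result is the following.

\begin{thm}\label{packet}
Assume \eqref{loc}, and let $A\ge1$.
\begin{itemize}
\item[(i)] There exist $a,C,\eps_0>0$ with the following property. Let $0<\eps\le\eps_0$, and let $R\ge0$ be an integer, with $R^{d-1}\le\eps^{-a}$ if $d\ge2$. With probability at least $1-\eps^A$, for all $|\beta|\le\eps$ and all $u(0)\in\U_R$, the solution of \eqref{nls} satisfies
$$\sup_{|t|\le\eps^{-A}}\ \sum_{|x|>R+C\log(1/\eps)}|u_x(t)|^2\le\eps^A.$$
\item[(ii)] For every $p\ge1$ and $R\ge0$,
$$\sup_{0<|\beta|\le1}\ \EE\left[\sup_{u(0)\in\U_R}\ \sup_{|t|\le|\beta|^{-A}}\ \sum_x|x|^p|u_x(t)|^2\right]<\infty.$$
\end{itemize}
\end{thm}

Part (ii) says that strong dynamical localization survives up to time $|\beta|^{-A}$. In particular, if spreading does occur, the time at which it starts cannot be a power of $1/|\beta|$. By scaling, the theorem can also be read as a result on small data for $\beta=\pm1$.

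The second application concerns states of positive density. Fix $\theta>0$ and $\zeta>M+2d$, and let $\beta>0$. Consider \eqref{nls} in the cube $B_L$, with $H_{B_L}$ in place of $H$. Its flow preserves the Gibbs probability measure
$$\nu(du)\ \propto\ \exp\Big(-\theta\Big(\langle u,(H_{B_L}+\zeta)u\rangle+\frac\beta2\sum_x|u_x|^4\Big)\Big)\,du.$$
Denote by $\phi_\gamma$ the eigenfunctions of $H_{B_L}$, and by $I_\gamma(t):=|\langle\phi_\gamma,u(t)\rangle|^2$ the actions, where $u(0)$ has law $\nu$.

\begin{thm}\label{gibbs}
Assume \eqref{loc}. For every $A\ge1$, there exist $a,C>0$, such that for all $\beta\in(0,1]$,
$$\limsup_{L\to\infty}\ \frac1{|B_L|}\,\EE\left[\sum_\gamma\ \sup_{|t|\le\beta^{-A}}\nu\left[(I_\gamma(t)-I_\gamma(0))^2\right]\right]\le C\beta^a.$$
\end{thm}

This is the counterpart for \eqref{nls}, in any dimension, of the bound on the decorrelation time in \cite{DHP}. Both theorems are derived from approximate first integrals. Their construction order by order is classical, and the use of time reversal to solve the successive equations is as in \cite{H,DHP}. The idea of stopping the mass with a non-resonant shell comes from \cite{WZ}.

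Our method gives no explicit dependence of the constants on $A$, and it says nothing about the limit $t\to\infty$ at fixed $\beta$, which remains open.

Theorems \ref{gram} and \ref{denom} are proved in Sections \ref{secgram} and \ref{secdenom}. Section \ref{secpacket} contains the construction of the approximate integrals and the proof of Theorem \ref{packet}, and Section \ref{secgibbs} the proof of Theorem \ref{gibbs}. Constants $C$ and $c$ may change from line to line. They never depend on $\Lambda$, $L$, $\beta$, $\eps$ or the realization of the potential.

\section{Proof of Theorem \ref{gram}}\label{secgram}
Let $g_\Lambda$ be the minimum of $1$ and of the gaps $E_{\alpha+1}-E_\alpha$. By Minami's estimate \cite{Mi} (see also \cite{AW1}), an interval $I$ contains two eigenvalues with probability at most $C|\Lambda|^2|I|^2$. Covering $[-M-2d,M+2d]$ by $O(1/t)$ overlapping intervals of length $2t$, we get
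\begin{equation}\label{minami}
\PP(g_\Lambda<t)\le C|\Lambda|^2\,t\quad\textrm{for all }t>0.
\end{equation}

Fix $k\ge1$. A {\it system on $B_r$} consists of a potential $v\in\RR^{B_r}$, real numbers $e_1,\dots,e_k$, signs $s_1,\dots,s_k\in\{\pm1\}$, and real functions $w_1,\dots,w_k$ on $B_r$, such that
\begin{equation}\label{rec}
\sum_{y\sim x}w_j(y)=(v_x-e_j)\,w_j(x)\quad\textrm{for all }x\in B_{r-1}\textrm{ and }j\le k.
\end{equation}
To a system we attach the numbers
$$F:=\sum_{x\in B_r}\Big(\sum_{j=1}^ks_jw_j(x)^2\Big)^2\quad\textrm{and}\quad\Delta:=\prod_{i<j}(e_i-e_j).$$
We call it {\it normalized} if $|v_x|\le M$, $|e_j|\le M+2d$ and $|w_j(x)|\le1$ for all $j$ and $x$, and if $\max_j|w_j(0)|=1$. The theorem will follow from a deterministic bound.

\begin{prop}\label{loja}
There exist $r\ge1$, $N\ge1$, $c>0$ and a nonzero polynomial $P$ on $\RR^{B_r}$, such that every normalized system on $B_r$ satisfies
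$$F\ge c\,|P(v)\,\Delta|^N.$$
\end{prop}

Indeed, let $\alpha_1,\dots,\alpha_k$ be distinct $r$-interior modes. The smallest eigenvalue of their Gram matrix is the minimum of $\|\sum_jb_j\varphi_{\alpha_j}^2\|_2^2$ over the unit vectors $b\in\RR^k$. Given $b$, set
$$\sigma^2:=\max_j|b_j|\,\varphi_{\alpha_j}(x_{\alpha_j})^2\ \ge\ k^{-1/2}|\Lambda|^{-1},$$
and let $y$ be the centre of a mode which achieves this maximum. Then
$$v_x:=V_{y+x},\qquad e_j:=E_{\alpha_j},\qquad w_j(x):=\sigma^{-1}|b_j|^{1/2}\varphi_{\alpha_j}(y+x),$$
together with signs such that $b_j=s_j|b_j|$, form a normalized system on $B_r$. Moreover $\|\sum_jb_j\varphi_{\alpha_j}^2\|_2^2\ge\sigma^4F$ and $|\Delta|\ge g_\Lambda^{k^2}$. Hence
\begin{equation}\label{detbound}
\lambda_{k,r}(\Lambda)\ge c\,|\Lambda|^{-2}\,g_\Lambda^{Nk^2}\min_{y\,:\,y+B_r\subset\Lambda}|P(V_{y+\cdot})|^N.
\end{equation}
Let $D\ge1$ be at least the degree of $P$. The subset of $[-M,M]^{B_r}$ where $|P|<t$ has Lebesgue measure at most $Ct^{1/D}$ (see for instance \cite{CW}). Set $N':=N(k^2+1)$. Since $\rho$ is bounded, \eqref{minami}, \eqref{detbound} and a union bound give
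$$\PP\left(\lambda_{k,r}(\Lambda)<c\,|\Lambda|^{-2}\,t^{N'}\right)\le C|\Lambda|^2\,t^{1/D}$$
for $t\le1$, and the bound is trivial for $t>1$. Choosing $t$ such that $c|\Lambda|^{-2}t^{N'}=2\tau$, we obtain Theorem \ref{gram} with $a=1/(N'D)$. \hfill$\square$

\subsection{Proof of Proposition \ref{loja}.}
We rely on the next lemma, proved in the following subsection.

\begin{lem}\label{generic}
There exists $r\ge1$ with the following property. If a system on $B_r$ satisfies $F=0$ and $\Delta\ne0$, and if the numbers $(v_x,x\in B_r)$ are algebraically independent over $\QQ$, then $w_j(0)=0$ for all $j$.
\end{lem}

With this value of $r$, the normalized systems form a compact semialgebraic set $X$. Let $Z\subset\RR^{B_r}$ be the image of $X\cap\{F=0,\ \Delta\ne0\}$ under the projection on the variable $v$. It is semialgebraic by the Tarski--Seidenberg theorem. Points with algebraically independent coordinates are dense, and by Lemma \ref{generic} none of them belongs to $Z$. So $Z$ has empty interior.

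Write $Z$ as a finite union of nonempty sets, each defined by one polynomial equation and finitely many strict inequalities. None of these sets is open, so none of the equations is trivial. Their product is a nonzero polynomial $P$ which vanishes on $Z$ (take $P=1$ if $Z$ is empty).

Thus $P(v)\Delta=0$ at every point of $X$ where $F=0$. The \L ojasiewicz inequality \cite[Corollary 2.6.7]{BCR} states that if $f_1$ and $f_2$ are continuous semialgebraic functions on a compact semialgebraic set, and $f_2$ vanishes wherever $f_1$ does, then $|f_2|^N\le C|f_1|$ for some $N$ and $C$. We apply it to $f_1=F$ and $f_2=P(v)\Delta$. \hfill$\square$

\subsection{Proof of Lemma \ref{generic}.}
Consider a system on $B_r$ as in the lemma. Let $S$ be the union of the supports of $w_1,\dots,w_k$, and suppose that $0\in S$. We show that $r$ is then bounded in terms of $k$ and $d$. Fix an integer $m$ with $k+1\le m\le r$, and let $\Gamma:=B_m\setminus B_{m-2}$.

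\medskip
\noindent{\it Step 1: most sites carry a fresh variable.}
Let $\KK$ be the field generated over $\QQ$ by the $e_j$ and by the $w_j(x)$, for $x\in\Gamma$ and $j\le k$. For each of the $2d$ unit vectors $\omega\in\ZZ^d$, and for $h\in\ZZ$, set
$$\KK_{\omega,h}:=\KK\left(v_y\ :\ y\in B_m,\ y\cdot\omega<h\right).$$
If $z\in B_{m-2}$, equation \eqref{rec} at the point $x=z-\omega$ expresses $w_j(z)$ in terms of $e_j$, of $v_x$, and of values $w_j(y)$ with $y\in B_m$ and $y\cdot\omega<z\cdot\omega$. By induction on $z\cdot\omega$, we get
\begin{equation}\label{adapted}
w_j(z)\in\KK_{\omega,h}\quad\textrm{for all }z\in B_m\textrm{ such that }z\cdot\omega\le h.
\end{equation}
The same induction shows that $w_j$ vanishes on $B_m$ if it vanishes on $\Gamma$. Since $0\in S$, it follows that $|S\cap\Gamma|\ge1$. So the transcendence degree of $\KK$ over $\QQ$ is at most
$$k+k|S\cap\Gamma|\le2k|S\cap\Gamma|.$$

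Say that $x\in B_m$ is {\it $\omega$-fresh} if $v_x$ is transcendental over $\KK_{\omega,x\cdot\omega}$, and {\it fresh} if it is $\omega$-fresh for every $\omega$. By induction on $x\cdot\omega$, each $v_x$, $x\in B_m$, is algebraic over the field obtained by adjoining to $\KK$ the $v_y$ with $y$ $\omega$-fresh. As the $v_x$ are algebraically independent, at least $|B_m|-2k|S\cap\Gamma|$ sites are $\omega$-fresh. Therefore
\begin{equation}\label{count}
\#\{x\in B_m\ :\ x\textrm{ is not fresh}\}\le4dk\,|S\cap\Gamma|.
\end{equation}

\medskip
\noindent{\it Step 2: the functions vanish where all nearby sites are fresh.}
For $i\ge0$, set
$$G_i(x):=\sum_{j=1}^ks_j\,e_j^{\,i}\,w_j(x)^2.$$
The assumption $F=0$ means that $G_0$ vanishes identically. We claim that if $x\in B_{m-1}$ is fresh and $G_i$ vanishes at all its neighbours, then $G_{i+1}(x)=0$.

To see this, fix $\omega$. By \eqref{rec} and \eqref{adapted}, we can write $w_j(x+\omega)=v_xw_j(x)+\eta_j$, where $w_j(x)$ and $\eta_j$ belong to $\KK_{\omega,x\cdot\omega}$. The polynomial
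$$T\mapsto\sum_js_j\,e_j^{\,i}\,(Tw_j(x)+\eta_j)^2$$
has its coefficients in this field, and its value at $T=v_x$ is $G_i(x+\omega)=0$. Since $v_x$ is transcendental over the field, the polynomial is zero. Considering its leading coefficient and its derivative at $v_x$, we find
$$G_i(x)=0\quad\textrm{and}\quad\sum_js_j\,e_j^{\,i}\,w_j(x)\,w_j(x+\omega)=0.$$
We sum the second identity over $\omega$ and use \eqref{rec}. This gives $v_xG_i(x)-G_{i+1}(x)=0$, and the claim follows.

By induction on $i$, we deduce that $G_i(x)=0$ whenever $x\in B_{m-i}$ and all the sites at distance less than $i$ from $x$ are fresh. In particular, if $x\in B_{m-k}$ and all the sites of $x+B_k$ are fresh, then $G_0(x)=\dots=G_{k-1}(x)=0$. This is a Vandermonde system in the unknowns $s_jw_j(x)^2$, with determinant $\pm\Delta\ne0$. Hence $x\notin S$.

\medskip
\noindent{\it Step 3: exponential growth.}
Let $\mathcal N(m):=|S\cap B_m|$ and $C_k:=4dk(2k+1)^d$. Step 2 and \eqref{count} show that $\mathcal N(m-k)\le C_k|S\cap\Gamma|$. Since $|S\cap\Gamma|=\mathcal N(m)-\mathcal N(m-2)$, we get
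$$\mathcal N(m-k-1)\le C_k\left(\mathcal N(m)-\mathcal N(m-k-1)\right).$$
This holds for all $k+1\le m\le r$, and $\mathcal N(0)=1$. So for every integer $j\le r/(k+1)$,
$$(1+1/C_k)^j\le\mathcal N(j(k+1))\le(2j(k+1)+1)^d.$$
This is impossible if $r$ is large enough in terms of $k$ and $d$. \hfill$\square$

\section{Proof of Theorem \ref{denom}}\label{secdenom}
Let $r$ be the largest of the radii, and $a_0\le1$ be at most the smallest of the exponents, given by Theorem \ref{gram} for $k=1,\dots,q$. Set $\tau:=\delta^{1/3}$ and $\eta:=(\tau/|\Lambda|)^{1/2}$. Outside an event of probability at most $C|\Lambda|^4\tau^{a_0}$, we have $g_\Lambda\ge\tau$ and $\lambda_{k,r}(\Lambda)>\tau$ for all $k\le q$. Then, for each vector $c$ as in the theorem, $\|\sum c_\alpha\varphi_\alpha^2\|_2^2\ge\tau$, so that $|\sum c_\alpha\varphi_\alpha(x)^2|\ge\eta$ for some $x\in\Lambda$.

Now fix a site $x\in\Lambda$ and a deterministic integer vector $c$ with $\sum|c_\alpha|\le q$. Freeze the potential outside $x$, and view $\Phi:=\sum c_\alpha E_\alpha$ as a function of $V_x$. As long as the spectrum is simple, perturbation theory gives
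$$E_\alpha'=\varphi_\alpha(x)^2\quad\textrm{and}\quad|E_\alpha''|=2\,\Big|\sum_{\alpha'\ne\alpha}\frac{\varphi_\alpha(x)^2\varphi_{\alpha'}(x)^2}{E_\alpha-E_{\alpha'}}\Big|\le\frac2{g_\Lambda}.$$
It remains to bound the probability of the event
$$\mathcal E_{c,x}:=\{g_\Lambda\ge\tau,\ |\Phi'|\ge\eta,\ |\Phi|\le\delta\}.$$
Cover $[-M,M]$ by at most $C/(\tau\eta)$ intervals of length $\tau\eta/(8q)$, and consider one which meets $\mathcal E_{c,x}$. The eigenvalues are $1$-Lipschitz in $V_x$, so on this whole interval $g_\Lambda\ge\tau/2$. There we have $|\Phi''|\le4q/\tau$, and thus $|\Phi'|\ge\eta/2$. The part of the interval where $|\Phi|\le\delta$ has therefore length at most $4\delta/\eta$. Consequently
$$\PP(\mathcal E_{c,x})\le\frac{C\delta}{\tau\eta^2}=C|\Lambda|\,\delta^{1/3}.$$
There are at most $(2|\Lambda|+1)^q|\Lambda|$ pairs $(c,x)$, and the theorem follows with $a=a_0/3$. \hfill$\square$

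\section{Proof of Theorem \ref{packet}}\label{secpacket}
We may assume that $A$ and $p$ are integers. From now on $\eps>0$ is small enough, depending on $A$ and on the model, and $|\beta|\le\eps$. We set
$$n:=4A+4,\qquad\ell:=\left\lceil\mu^{-1}(2n+7)\log(1/\eps)\right\rceil,\qquad W:=(2n+5)\,\ell.$$

\subsection{A typical behaviour for the modes.}
Given a finite set $\Lambda$, let $\Omega_\Lambda$ be the event on which:
\begin{itemize}
\item[(a)] $|\varphi_\alpha(x)|\le\eps^{n+2}$ for all modes $\alpha$ and all $x\in\Lambda$ with $|x-x_\alpha|>\ell$;
\item[(b)] $|\sum c_\alpha E_\alpha|\ge\eps^{1/4}$ for all nonzero integer vectors $c$, supported on the $2\ell$-interior modes and with $\sum|c_\alpha|\le2n+2$;
\item[(c)] $g_\Lambda\ge\eps^{1/4}$.
\end{itemize}
It depends only on the potential in $\Lambda$.

\begin{lem}\label{typical}
There exist $\kappa\in(0,1/40]$ and $a_1\in(0,1/6]$, such that $\PP(\Omega_\Lambda^c)\le\eps^{a_1}$ whenever $|\Lambda|\le\eps^{-\kappa}$.
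\end{lem}

\begin{proof}
By definition of the centres, for all $x,y\in\Lambda$,
\begin{equation}\label{centre}
\sum_{\alpha\,:\,x_\alpha=y}\varphi_\alpha(x)^2\le Q_\Lambda(x,y).
\end{equation}
So by \eqref{loc} and Markov's inequality, (a) fails with probability at most
$$C_0|\Lambda|^2e^{-\mu\ell}\eps^{-2n-4}\le C_0|\Lambda|^2\eps^3.$$
Let $r$ and $a$ be given by Theorem \ref{denom} for $q=2n+2$. Since $2\ell\ge r$ for small $\eps$, (b) fails with probability at most $C|\Lambda|^{2n+6}\eps^{a/4}$. By \eqref{minami}, (c) fails with probability at most $C|\Lambda|^2\eps^{1/4}$. It suffices to take $\kappa$ and $a_1$ small enough.
\end{proof}

\subsection{Approximate first integrals.}
Let $u(t)$ satisfy \eqref{nls} at every site of $\Lambda$, and set $z_\alpha:=\sum_{x\in\Lambda}\varphi_\alpha(x)u_x$. Let $\partial\Lambda$ be the set of pairs $(x,y)$ with $x\in\Lambda$, $y\notin\Lambda$ and $x\sim y$. Then
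\begin{equation}\label{modes}
i\dot z_\alpha=\partial_{\bar z_\alpha}(h_0+\beta h)+b_\alpha,
\end{equation}
where
$$h_0:=\sum_\alpha E_\alpha|z_\alpha|^2,\qquad h:=\frac12\sum_{x\in\Lambda}|u_x|^4,\qquad b_\alpha:=-\sum_{(x,y)\in\partial\Lambda}\varphi_\alpha(x)\,u_y.$$
Let $\Lambda^+$ consist of $\Lambda$ and its neighbours, and set $Y:=1+\|u\|_{\ell^2(\Lambda^+)}$. On $\Omega_\Lambda$, property (a) gives
\begin{equation}\label{bdry}
|b_\alpha|\le2d\,|\Lambda|\,\eps^{n+2}\,Y\quad\textrm{for every $2\ell$-interior mode }\alpha.
\end{equation}
For a polynomial $P$ in the variables $(z_\alpha,\bar z_\alpha)$, we denote by $\|P\|$ the sum of the moduli of its coefficients. Note that $|P|\le\|P\|\,Y^{\deg P}$.

\begin{prop}\label{integral}
Assume that $|\Lambda|\le\eps^{-\kappa}$ and that $\Omega_\Lambda$ holds. Let $\A$ be a set of modes, and $J_0:=\sum_{\alpha\in\A}|z_\alpha|^2$. Let $\Sigma\subset\ZZ^d$ be such that $\dist(\Sigma,\Lambda^c)>(2n+2)\ell$, and such that $x_\alpha\in\Sigma$ whenever $\alpha\in\A$ and $|x_\alpha-x_{\alpha'}|\le2\ell$ for some $\alpha'\notin\A$. Then there is a real-valued polynomial $K$ such that
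\begin{itemize}
\item[(i)] $\|K\|\le\eps^{1/2}$, and the monomials of $K$ have degree between $4$ and $2n+2$;
\item[(ii)] $K$ only involves modes whose centre is within distance $2n\ell$ of $\Sigma$;
\item[(iii)] for every $u$ which satisfies \eqref{nls} on $\Lambda$,
$$\Big|\frac d{dt}(J_0+K)-2\im\sum_{\alpha\in\A}\bar z_\alpha b_\alpha\Big|\le\eps^{n/2}\,Y^{2n+4}.$$
\end{itemize}
\end{prop}

\begin{proof}
We first truncate the interaction. We have
$$h=\frac12\sum_{\alpha_1,\dots,\alpha_4}T_{\alpha_1\dots\alpha_4}\,z_{\alpha_1}z_{\alpha_2}\bar z_{\alpha_3}\bar z_{\alpha_4},\qquad T_{\alpha_1\dots\alpha_4}:=\sum_{x\in\Lambda}\prod_{i=1}^4\varphi_{\alpha_i}(x),$$
and $|T_{\alpha_1\dots\alpha_4}|\le1$. Let $h_1$ be the sum of the terms whose four centres are at mutual distances at most $2\ell$. For any other term, (a) shows that $|T_{\alpha_1\dots\alpha_4}|\le|\Lambda|\eps^{n+2}$. Thus
$$\|h_1\|\le|\Lambda|^4\quad\textrm{and}\quad\|h-h_1\|\le|\Lambda|^5\eps^{n+2}.$$
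Define the bracket
$$[P,P']:=\sum_\alpha\left(\partial_{z_\alpha}P\,\partial_{\bar z_\alpha}P'-\partial_{\bar z_\alpha}P\,\partial_{z_\alpha}P'\right).$$
It satisfies $\|[P,P']\|\le(\deg P)(\deg P')\|P\|\|P'\|$. Moreover, for multi-indices $\mathbf j$ and $\mathbf k$,
$$[z^{\mathbf j}\bar z^{\mathbf k},h_0]=\Big(\sum_\alpha(\mathbf j_\alpha-\mathbf k_\alpha)E_\alpha\Big)\,z^{\mathbf j}\bar z^{\mathbf k}.$$
Call a polynomial with real coefficients {\it even} (resp. {\it odd}) if exchanging $z$ and $\bar z$ leaves it unchanged (resp. changes its sign). Even polynomials are real-valued, and $J_0$ and $h_1$ are even. The bracket of two even polynomials is odd, and an odd polynomial contains no monomial with $\mathbf j=\mathbf k$.

We construct by induction even polynomials $J_1,\dots,J_n$, such that $J_m$ is homogeneous of degree $2m+2$, only involves modes centred within distance $2m\ell$ of $\Sigma$, and solves
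\begin{equation}\label{homol}
[J_m,h_0]=-[J_{m-1},h_1].
\end{equation}
Let us check that the right-hand side only involves such modes. For $m=1$, a monomial of $h_1$ has zero bracket with $J_0$ if its modes are all in $\A$, or all outside $\A$. Each remaining monomial contains a mode centred in $\Sigma$, and its other centres are within distance $2\ell$ of this one. For $m\ge2$, we use the induction hypothesis and the fact that two monomials with no common mode have zero bracket.

All the modes in question are $2\ell$-interior, by the assumption on $\Sigma$. The right-hand side of \eqref{homol} is odd, so each of its monomials has $\mathbf j\ne\mathbf k$. We define $J_m$ by dividing the coefficient of $z^{\mathbf j}\bar z^{\mathbf k}$ by $\sum(\mathbf j_\alpha-\mathbf k_\alpha)E_\alpha$, which has modulus at least $\eps^{1/4}$ by (b). The result is even, and
$$\|J_m\|\le8n\,|\Lambda|^4\eps^{-1/4}\,\|J_{m-1}\|.$$
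Since $\|J_0\|\le|\Lambda|\le\eps^{-1/40}$, we get $\|\beta^mJ_m\|\le(8n\eps^{5/8})^m\le2^{-m}\eps^{m/2}$ for $1\le m\le n$. So $K:=\sum_{m=1}^n\beta^mJ_m$ satisfies (i) and (ii).

Set $J:=J_0+K$. By \eqref{homol} and $[J_0,h_0]=0$, we have $[J,h_0+\beta h_1]=\beta^{n+1}[J_n,h_1]$. Hence \eqref{modes} gives
\begin{align*}
\frac{dJ}{dt}-2\im\sum_{\alpha\in\A}\bar z_\alpha b_\alpha=&-i\beta^{n+1}[J_n,h_1]-i\beta[J,h-h_1]\\
&-i\sum_\alpha\left(b_\alpha\partial_{z_\alpha}K-\bar b_\alpha\partial_{\bar z_\alpha}K\right).
\end{align*}
The three terms on the right are bounded by $CY^{2n+4}$ times, respectively, $\eps^{1+n/2}|\Lambda|^4$, $\eps^{n+2}|\Lambda|^6$ and $\eps^{n+2}|\Lambda|$. For the last one we used (ii) and \eqref{bdry}. As $|\Lambda|\le\eps^{-1/40}$, this proves (iii).
\end{proof}

\subsection{The mass outside a shell.}
We now take $\Lambda=B_{R_2}\setminus B_{R_1}$, for integers $-1\le R_1<R_2$, so that $\Lambda$ is a cube when $R_1=-1$. For a solution of \eqref{nls} on $\ZZ^d$ with norm at most one, and $r\in\ZZ$, set
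$$m_r(t):=\sum_{|x|>R_2}|u_x(t)|^2+\sum_{\alpha\,:\,|x_\alpha|>r}|z_\alpha(t)|^2\ \le\ 1.$$

\begin{lem}\label{shell}
Assume that $|\Lambda|\le\eps^{-\kappa}$ and that $\Omega_\Lambda$ holds. Let $0\le r\le R_2-W$, with $r\ge R_1+W$ if $R_1\ge0$. Then for all $|t|\le\eps^{-A}$,
$$m_r(t)\le m_r(0)+\eps^{1/2}\left(m_{r-W}(0)+m_{r-W}(t)\right)+\eps^{A+1}.$$
\end{lem}

\begin{proof}
Apply Proposition \ref{integral} with
$$\A=\{\alpha:|x_\alpha|\le r\}\quad\textrm{and}\quad\Sigma=\{x:r-2\ell\le|x|\le r\}.$$
The modes involved in $K$ satisfy $|x_\alpha|>r-W$, so for them $|z_\alpha|^2\le m_{r-W}\le1$. Hence $|K|\le\eps^{1/2}m_{r-W}$.

Let $m_{\rm in}:=\sum_{y\in B_{R_1}}|u_y|^2$, so that $m_r+J_0+m_{\rm in}=\|u\|_2^2$ is constant. Let also $u^\A_x:=\sum_{\alpha\in\A}z_\alpha\varphi_\alpha(x)$. From \eqref{nls} and the definition of $b_\alpha$,
$$\frac{dm_{\rm in}}{dt}+2\im\sum_{\alpha\in\A}\bar z_\alpha b_\alpha=2\im\sum_{\substack{(x,y)\in\partial\Lambda\\|y|\le R_1}}\overline{(u_x-u^\A_x)}\,u_y-2\im\sum_{\substack{(x,y)\in\partial\Lambda\\|y|>R_2}}\overline{u^\A_x}\,u_y.$$
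In the first sum, $x$ is at distance more than $\ell$ from the centres of all modes outside $\A$. In the second, it is at distance more than $\ell$ from the centres of all modes of $\A$. By (a), the right-hand side is at most $4d|\Lambda|^2\eps^{n+2}$ in modulus. Together with Proposition \ref{integral} (iii) and $Y\le2$, this gives
$$\Big|\frac d{dt}(m_r-K)\Big|\le C\eps^{n/2}=C\eps^{2A+2}.$$
The lemma follows by integration.
\end{proof}

\subsection{Proof of Part (i).}
Consider a shell $\Lambda$ with $R_1\ge R$ and $R_2=R_1+(2A+3)W$. Assume that $|\Lambda|\le\eps^{-\kappa}$ and that $\Omega_\Lambda$ holds. If $u(0)\in\U_R$, then $m_r(0)=0$ for every $r$. Set
$$f_j:=\sup_{|t|\le\eps^{-A}}m_{R_1+jW}(t).$$
We have $f_0\le1$, and Lemma \ref{shell} gives $f_j\le\eps^{1/2}f_{j-1}+\eps^{A+1}$ for $1\le j\le2A+2$. Hence $f_{2A+2}\le3\eps^{A+1}\le\eps^A$. In particular the mass outside $B_{R_2}$ is at most $\eps^A$ for $|t|\le\eps^{-A}$.

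Now take $\lceil A/a_1\rceil$ consecutive disjoint shells of this width, the first one with $R_1=R$. They are contained in the cube of radius $R+C\log(1/\eps)$. Each has at most $C(R+\ell)^{d-1}\ell$ sites, which is less than $\eps^{-\kappa}$ under our assumption on $R$, with $a=\kappa/2$. The corresponding events $\Omega_\Lambda$ are independent. By Lemma \ref{typical}, at least one of them holds with probability at least $1-\eps^A$. \hfill$\square$

\subsection{Proof of Part (ii).}
Here the constants may also depend on $p$ and $R$. We take $\eps=|\beta|$, and write $\sup$ for the supremum over $u(0)\in\U_R$ and $|t|\le\eps^{-A}$. Set $\langle x\rangle:=1+|x|$.

We start with a ballistic bound. For a bounded real weight $\chi$, the potential and the nonlinearity do not contribute to the derivative of $\|\chi u\|_2^2$, so that $\|\chi u\|_2$ varies at speed at most $\|(\chi H-H\chi)u\|_2$. If $\chi$ is a truncation of $\langle x\rangle^p$, this speed is at most $C\|\langle x\rangle^{p-1}u\|_2$. By induction on $p$,
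\begin{equation}\label{ballistic}
\|\langle x\rangle^pu(t)\|_2\le C(1+|t|)^p.
\end{equation}
This proves the result for $\eps$ bounded away from zero, so we can assume that $\eps$ is small.

Apply Part (i) with $2pA$ in place of $A$. It gives an integer $R'$, with $R\le R'\le C\log(1/\eps)$, such that
$$\EE\left[\sup\|u(t)\|_{\ell^2(B_{R'}^c)}\right]\le2\eps^{pA}.$$
By the Cauchy--Schwarz inequality and \eqref{ballistic}, it follows that
\begin{equation}\label{outer}
\EE\Big[\sup\sum_{|x|>R'}|x|^p|u_x(t)|^2\Big]\le C.
\end{equation}

To treat the other sites, let $\Lambda:=B_{R'+W}$ and $0\le r\le R'$. Let $\Pi$ be the orthogonal projection of $\ell^2(\ZZ^d)$ on the span of the $\varphi_\alpha$ with $|x_\alpha|\le r$, extended by zero outside $\Lambda$. Then $m_r=\|u-\Pi u\|_2^2$. Using the Cauchy--Schwarz inequality and \eqref{centre}, we get
$$\sum_{|x|>2r}|u_x(t)|^2\le2m_r(t)+2\sum_{|x|>2r,\ |y|\le r}Q_\Lambda(x,y),$$
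and
$$m_r(0)\le\sum_{|x|\le R,\ |y|>r}Q_\Lambda(x,y),$$
where the sums involving $Q_\Lambda$ are restricted to $x,y\in\Lambda$. On $\Omega_\Lambda$, Lemma \ref{shell} gives $m_r(t)\le m_r(0)+3\eps^{1/2}$. Thus, by \eqref{loc} and Lemma \ref{typical},
$$\EE\Big[\sup\sum_{|x|>2r}|u_x(t)|^2\Big]\le Ce^{-\mu r/2}+C\eps^{a_1}.$$
Finally,
$$\sum_{|x|\le R'}|x|^p|u_x|^2\le C\sum_{r=0}^{R'}(1+r)^{p-1}\sum_{|x|>2r}|u_x|^2.$$
The expected supremum of the left-hand side is therefore at most $C+C\eps^{a_1}(1+R')^p$, which is bounded. With \eqref{outer}, this proves Part (ii). \hfill$\square$

\section{Proof of Theorem \ref{gibbs}}\label{secgibbs}
We keep the notation of Section \ref{secpacket}, with $\eps=\beta$. The density of $\nu$ is the product of an even log-concave function and of a centred Gaussian density, whose covariance is bounded uniformly in $L$ and in the potential. By the Brascamp--Lieb moment inequality \cite[Theorem 5.1]{BL}, for all $s\ge1$ and all real vectors $\phi$,
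\begin{equation}\label{BLineq}
\nu\left[|\langle\phi,u\rangle|^s\right]\le C_s\|\phi\|_2^s.
\end{equation}
Set
$$D_\gamma:=\sup_{|t|\le\eps^{-A}}\nu\left[(I_\gamma(t)-I_\gamma(0))^2\right].$$
By \eqref{BLineq} and the invariance of $\nu$, we have $D_\gamma\le C$. So we can assume that $\eps$ is small. Since $\sum_\gamma D_\gamma=\sum_x\sum_\gamma\phi_\gamma(x)^2D_\gamma$, and $\sum_\gamma\phi_\gamma(x)^2=1$ for each $x$, it suffices to prove that
\begin{equation}\label{goal}
\EE\Big[\sum_\gamma\phi_\gamma(x)^2D_\gamma\Big]\le C\eps^{a_1}\quad\textrm{for all }x\in B_{L-W-1}.
\end{equation}

Fix such an $x$, and let $\Lambda:=x+B_W$. Say that $\gamma$ is {\it attached} to $x$ if $\sum_{|y-x|>\ell}|\phi_\gamma(y)|\le\eps^{n+2}$. By \eqref{loc},
\begin{equation}\label{unattached}
\EE\Big[\sum_{\gamma\textrm{ not attached}}\phi_\gamma(x)^2\Big]\le\eps^{-n-2}\sum_{|y-x|>\ell}\EE[Q_{B_L}(x,y)]\le C\eps.
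\end{equation}

Suppose now that $\Omega_\Lambda$ holds and that $\gamma$ is attached to $x$. Let $E$ be the eigenvalue of $\phi_\gamma$, and let $\phi'$ be the product of $\phi_\gamma$ and the indicator function of $x+B_\ell$. Then
$$\|\phi_\gamma-\phi'\|_2\le\eps^{n+2}\quad\textrm{and}\quad\|(H_\Lambda-E)\phi'\|_2\le C\eps^{n+2}.$$
By (c), all the eigenvalues of $H_\Lambda$, except at most one, are at distance at least $\eps^{1/4}/2$ from $E$. The component of $\phi'$ on the corresponding eigenfunctions has norm at most $C\eps^{n+7/4}$. So there is a mode $\alpha$ of $\Lambda$ such that, for a suitable choice of sign, $\|\phi_\gamma\pm\varphi_\alpha\|_2\le\eps$. Outside $x+B_\ell$ we then have $|\varphi_\alpha|\le2\eps<|\Lambda|^{-1/2}$, and thus $|x_\alpha-x|\le\ell$. Moreover \eqref{BLineq} gives
\begin{equation}\label{match}
\left\|I_\gamma-|z_\alpha|^2\right\|_{L^2(\nu)}\le C\eps.
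\end{equation}

We apply Proposition \ref{integral} with $\A=\{\alpha\}$ and $\Sigma=\{x_\alpha\}$. In view of \eqref{bdry},
$$\Big|\frac d{dt}\left(|z_\alpha|^2+K\right)\Big|\le2\eps^{n/2}\,Y^{2n+4}.$$
By \eqref{BLineq} and H\"older's inequality,
$$\|K\|_{L^2(\nu)}\le C\eps^{1/2}\quad\textrm{and}\quad\|Y^{2n+4}\|_{L^2(\nu)}\le C|\Lambda|^{n+2}.$$
Here $|\Lambda|\le C\log^d(1/\eps)$. We integrate in time, and use the invariance of $\nu$ and \eqref{match}. This gives
$$D_\gamma^{1/2}\le C\eps+C\eps^{1/2}+C\eps^{n/2-A}|\Lambda|^{n+2}\le C\eps^{1/2}.$$
Therefore, by \eqref{unattached} and Lemma \ref{typical}, the left-hand side of \eqref{goal} is at most $C\eps+C\,\PP(\Omega_\Lambda^c)\le C\eps^{a_1}$. This proves \eqref{goal} and the theorem. \hfill$\square$

\end{document}
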